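\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\tx}{\tilde x}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Quantum ergodicity without classical ergodicity\\ on a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The converse of the quantum ergodicity theorem is shown to fail for
Laplacians on smooth closed Riemannian manifolds. The product of a closed
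hyperbolic surface and a circle carries smooth metrics, arbitrarily close to
the product metric, whose geodesic flow has exactly two ergodic components and
for which every orthonormal basis of eigenfunctions is quantum ergodic.
\end{abstract}

\section{Introduction}
\label{sec1}

If the geodesic flow of a closed Riemannian manifold is ergodic, then almost all
members of any orthonormal basis of Laplace eigenfunctions become
equidistributed in phase space. This is the quantum ergodicity theorem of
Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shn74,Zel87,Col85}. It is
natural to ask whether the implication can be reversed, and Zelditch lists this
question as Problem~6 in \cite{Zel02}. One has to require equidistribution for
\emph{every} eigenbasis, since already the round sphere has some quantum ergodic
bases \cite{Zel92}. Ergodicity is known to follow if one assumes in addition
that the matrix elements near the diagonal are small \cite{Zel90,Sun97}.

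For billiards the answer is negative. Gutkin \cite{Gut09} found plane tables
whose phase space consists of two ergodic halves that are exchanged by time
reversal, so that real eigenfunctions cannot distinguish them. Related track
billiards are studied in \cite{BunDel09}. In these systems the chaotic motion
comes from reflections at a boundary that is only piecewise smooth. To our
knowledge the question has remained open in the original setting of a smooth
metric on a manifold without boundary. To follow Gutkin's plan there, one needs
a smooth geodesic flow that conserves a sign and nothing else. One must also
exclude the spectral degeneracies that would allow an eigenbasis to detect this
sign.

Our aim is to construct such a metric. We borrow the language of group extensions from the treatment of
spin~$1/2$ by Bolte and Glaser \cite{BolGla00}. They observed that an internal
degree of freedom enters Egorov's theorem through a conjugation of matrix valued
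symbols, so that the relevant classical system is a compact group extension of
the underlying flow. By an example, which they attribute to Keppeler, they also
showed that a Pauli matrix commuting with the Hamiltonian polarises the
eigenvectors and thereby destroys quantum ergodicity. A similar effect works here in the
opposite direction. Our manifold has a reflection symmetry, which makes its
geodesic flow a $\Z_2$-extension and its wave functions two-component spinors.
The reflection acts as the Pauli matrix $\sigma_1$, whereas the only classical
constant of motion is proportional to $\sigma_3$. Polarisation along $\sigma_1$
then hides the failure of ergodicity. The result is Theorem~\ref{main}.

Most of the work is classical. On the product of a hyperbolic surface and a
circle the geodesic flow is a family of circle extensions of an Anosov flow,
indexed by the momentum along the circle. We destroy the conservation of this
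momentum but keep that of its sign. To this end we use the change of momentum
along a homoclinic geodesic, a device familiar from Arnold diffusion
\cite{DelLlaSea00}. The passage from there to ergodicity follows the philosophy
of accessibility in partially hyperbolic dynamics \cite{BriPes74,BurWil10}.
The theorems of that subject do not apply directly, because our hyperbolicity
degenerates along a family of closed geodesics, and we therefore give a direct
proof. Degenerating hyperbolicity also occurs in \cite{HuPesTal13}, and ergodic
geodesic flows on product manifolds were constructed by other means in
\cite{BurGer94}.

Section~\ref{sec2} introduces the metrics. In section~\ref{sec3} we construct
stable and unstable curves and determine all invariant functions.
Section~\ref{sec4} contains the main theorem, and section~\ref{sec5} discusses
its interpretation and the role of degeneracies.

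\section{Geometric background}
\label{sec2}

Let $(N,h_0)$ be a closed connected oriented surface of curvature $-1$. We
identify its unit tangent and cotangent bundles with
$SN=\Gamma\backslash\mathrm{PSL}(2,\R)$. The geodesic flow and the stable and
unstable horocycle flows are generated by left invariant fields $G,H^s,H^u$,
with
\begin{equation}
[G,H^s]=H^s\ ,\qquad [G,H^u]=-H^u\ .
\end{equation}
We fix a closed orbit $\gamma$ of $G$ and an orbit $c\ne\gamma$ that converges
to $\gamma$ in both time directions. The same letters denote their projections
to $N$. Since $c$ accumulates only on $\gamma$, there is an open disc
$D\subset N$ that is crossed by $c$, and whose closure misses $\gamma$ and meets
$c$ in a single arc. We also fix an open disc $D_0$ with
$\overline{D_0}\subset D\setminus c$.

Let $h$ be a metric on $N$ that equals $h_0$ outside $D_0$. For $L\in[1,2]$ put
$M=N\times\R/L\Z$, with points $(y,x)$.

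\begin{defn}
Let $\cE$ be the Fr\'echet space of real functions $\eta\in C^\infty(M)$ such
that
\begin{enumerate}
\item $\eta(y,x)=0$ for $y\notin D$,
\item $\eta(y,-x)=-\eta(y,x)$,
\item the derivative of $\eta$ normal to $c$ vanishes on $c\times\R/L\Z$.
\end{enumerate}
To a small $\eta\in\cE$ we associate the metric
\begin{equation}
\label{metric}
g_\eta=h+f^2\,dx^2\ ,\qquad
f=\frac{1+\partial_x\eta}{\sqrt{1-|d_y\eta|_h^2}}\ .
\end{equation}
Its geodesic flow on $S^*M$ is denoted by $\Phi^t$, the generator by $X$, and
the normalised Liouville measure by $m$.
\end{defn}

By property 2.\ the reflection $\iota(y,x)=(y,-x)$ is an isometry. By
property 3.\ the normal derivative of $f$ vanishes on the immersed cylinder
$c\times\R/L\Z$, so this cylinder is totally geodesic. The momentum $p$
conjugate to $x$ obeys $\dot p=p^2f^{-3}\partial_xf$. Hence the open sets
\begin{equation}
U^\pm=\{\pm p>0\}\subset S^*M
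\end{equation}
are invariant. They are exchanged by $\iota$, and each has measure $1/2$. In
particular $\Phi^t$ is never ergodic.

The special form of $f$ gives control over the geodesics that run nearly
parallel to the circle. To describe them we use the homogeneous space
\begin{equation}
\Omega=SN\times\R/L\Z\times\R\ ,
\end{equation}
with points $(z,\tx,\ell)$. We give it the complete metric in which
\begin{equation}
\label{frame}
H^s,\quad H^u,\quad G,\quad \partial_{\tx},\quad \tfrac1{100}\partial_\ell
\end{equation}
is an orthonormal frame. All $C^k$-norms on $\Omega$ refer to this frame.

\begin{lemma}
\label{normal}
An invariant open subset of $S^*M$ of full measure can be identified with
$\Omega$ in such a way that
\begin{equation}
\label{X}
X=\tanh\ell\ \partial_{\tx}+\rho\,(G+Y)\ ,\qquad \rho=\frac1{\cosh\ell}\ .
\end{equation}
The field $Y$ is bounded in $C^2$, and $\|Y\|_{C^2}\to0$ as
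$(h,\eta)\to(h_0,0)$. Over $N\setminus D$ one has $Y=0$, $\tx=x$ and
$p=\tanh\ell$, and $z$ is the direction of motion in $N$. Moreover,
$\dv_m H^s$ is bounded.
\end{lemma}

\begin{proof}
Put $\tx=x+\eta$. By (\ref{metric}) the gradient $V$ of $\tx$ has length one,
and $\iota$ reverses $V$. The orbit of $V$ through $(y,0)$ reaches the surface
$\{\tx=L/2\}=\{x=L/2\}$ at time $L/2$. This surface and $\{x=0\}$ are fixed
pointwise by $\iota$, so the orbit passes through the same point at time
$-L/2$. It is therefore $L$-periodic. We label the orbits by their initial
points in $N$. This gives new product coordinates on $M$, unchanged over
$N\setminus D$, in which $g_\eta=d\tx^2+h_{\tx}$. The metrics $h_{\tx}$ tend
smoothly to $h_0$ as $(h,\eta)\to(h_0,0)$.

Let $\tau$ and $\xi\in T^*N$ be the new momenta. The set $\{\xi=0\}$ of
\emph{vertical} covectors is invariant, and we remove it. Write $\xi=|\xi|z$,
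where the norm is that of $h_0$. The Hamiltonian then reads
$\frac12\tau^2+\frac12|\xi|^2(1+\kappa(z,\tx))$ with a small function $\kappa$.
By homogeneity the equations of motion have the form
\[
\dot z=|\xi|(G+Y_1)\ ,\quad \tfrac{d}{dt}|\xi|=b|\xi|^2\ ,\quad
\dot{\tx}=\tau\ ,\quad \dot\tau=-\tfrac12|\xi|^2\partial_{\tx}\kappa\ .
\]
Here $Y_1$ and $b$ depend only on $(z,\tx)$, and they are linear in $\kappa$ and
its first derivatives. Define $\ell$ by $\sinh\ell=\tau/|\xi|$. On $S^*M$ we
obtain
\[
|\xi|=\frac{\rho}{\sqrt{1+\kappa\rho^2}}\ ,\qquad
\tau=\frac{\tanh\ell}{\sqrt{1+\kappa\rho^2}}\ ,\qquad
\dot\ell=-\rho\,\bigl(\tfrac12|\xi|\,\partial_{\tx}\kappa+b\tau\bigr)\ .
\]
This proves (\ref{X}) and the statements on $Y$. Finally, $m$ is a constant
multiple of $\rho^2(1+\kappa\rho^2)^{-3/2}\,dz\,d\tx\,d\ell$, and $H^s$
preserves $dz$.
\end{proof}

We always assume $\|Y\|_{C^1}\le1$. Then $|\dot\ell|\le\rho$, so that $1/\rho$
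changes at most at unit speed. Consequently
\begin{equation}
\label{slow}
\varsigma_t(w):=\int_0^t\rho(\Phi^{t'}w)\,dt'\ \ge\ \log\bigl(1+t\rho(w)\bigr)\ .
\end{equation}

On the cylinder $c\times\R/L\Z$, to which $V$ is tangent, a non-vertical
geodesic crosses the orbits of $V$ at a speed comparable to $\rho$. By
(\ref{slow}) it passes through $D$ in finite time. Fix a point $y_-$ of $c$
before $D$, and consider the geodesic on the cylinder that leaves $(y_-,x)$
forwards along $c$ with momentum $p=\tanh\ell$. We denote its momentum behind
$D$ by $\tanh\ell'(x,\ell)$.

\begin{defn}
The metric $g_\eta$ is called \emph{scattering} if, for every $\ell\ne0$, the
function $x\mapsto\ell'(x,\ell)$ is not constant.
\end{defn}

\begin{lemma}
\label{generic}
Let $\cU\subset\cE$ be a small convex open neighbourhood of zero. For $\eta$ in
a residual subset of $\cU$, all the metrics $g_{\ve\eta}$ with $0<\ve\le1$ are
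scattering.
\end{lemma}

\begin{proof}
Fix four distinct points $x_0,\dots,x_3$ of the circle. We first show that, for
each $\eta\in\cU$ and $\ell\ne0$, the four numbers $\ell'(x_i,\ell)$ can be
varied independently, to first order, by varying $\eta$.

We work on the cylinder. Varying the identity $|d\tx|=1$ gives
$V(\delta\eta)=(\partial_x\tx)^2f^{-3}\delta f$. The Hamiltonian therefore
changes by
\[
\delta H=-(p/\partial_x\tx)^2\,V(\delta\eta)\ .
\]
Let $\beta_0(t)$ be one of the four geodesics, and let $\beta_a(t)$ be the
geodesic whose outgoing end is that of $\beta_0$ translated by $a$ in $x$. The
outgoing momentum is a first integral $P$ of the unperturbed motion. Its
Hamiltonian field commutes with the flow and equals $\partial_x$ on the
outgoing end, so it generates the family $\beta_a$. Up to sign, the variation of
the outgoing momentum of $\beta_0$ is thus
\begin{equation}
\label{melnikov}
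\int\{P,\delta H\}(\beta_0(t))\,dt
=\pm\frac{d}{da}\Big|_{a=0}\int\delta H(\beta_a(t))\,dt\ .
\end{equation}

The Jacobi field $\partial_a\beta_a$ is transverse to $\beta_0$ on the outgoing
end, and hence at all but isolated times. The four geodesics and their images
under $\iota$ are eight distinct simple geodesics on the cylinder, so they have
finitely many intersections over $D$. We can therefore choose a point of
$\beta_0$ over $D$ that lies on none of the other seven and near which $(a,t)$
are coordinates. There $V(a)\ne0$, because $\beta_0$ is nowhere vertical.

Take $\delta\eta=\frac12a^2\chi$, where $\chi\ge0$ is a small bump function at
this point. Extend it oddly in $x$, and then off the cylinder to an element of
$\cE$. The other three geodesics are unaffected, while (\ref{melnikov}) equals
$\pm\int(p/\partial_x\tx)^2V(a)\chi\,dt$. This is not zero, since $p$ does not
vanish on $\beta_0$.

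It follows that the map
\[
(\eta,\ve,\ell)\longmapsto
\bigl(\ell'(x_i,\ell)-\ell'(x_0,\ell)\bigr)_{i=1,2,3}\in\R^3\ ,
\]
computed with the metric $g_{\ve\eta}$, has surjective derivative in $\eta$.
Let $J\subset(0,1]\times(\R\setminus\{0\})$ be compact. Through any given $\eta$
there is a small finite dimensional family of perturbations on which this
derivative is surjective for all $(\ve,\ell)$ near $J$. The zero set has
codimension three, and $(\ve,\ell)$ accounts for only two dimensions. Hence
almost every member of the family has no zero in $J$. The set of $\eta$ for
which $\ell'(\cdot,\ell)$ is non-constant for all $(\ve,\ell)\in J$ is therefore
dense. It is also open, and countably many sets $J$ suffice.
\end{proof}

\section{Classical time evolution and invariant functions}
\label{sec3}

We shall have to restrict measurable invariant functions to submanifolds of
measure zero. The following elementary fact will be used repeatedly.

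\begin{lemma}
\label{compose}
Let $\alpha_n,\beta_n$ be measurable maps from a finite measure space into a
fixed compact subset of a Riemannian manifold. Suppose that their image measures
have uniformly bounded densities and that
$\operatorname{dist}(\alpha_n,\beta_n)\to0$ uniformly. Then
$\|F\circ\alpha_n-F\circ\beta_n\|_{L^1}\to0$ for every bounded measurable $F$.
\end{lemma}

\begin{proof}
This is clear for continuous $F$. The bound on the densities allows us to
approximate $F$ in $L^1$ by continuous functions, uniformly in $n$.
\end{proof}

Testing against continuous functions also shows that a bound on image densities
passes to locally uniform limits of maps.

Our first ingredient is a version of the stable manifold theorem and of Hopf's
argument. The methods are standard, and the last step is the $L^p$-form of
Hopf's argument, as in \cite{Cou07}. We include the proof because $\Omega$ is
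not compact and the contraction rate $\rho$ tends to zero at its ends.

\begin{prop}
\label{stable}
If $\|Y\|_{C^1}$ is small, there is a continuous vector field $e^s=H^s+\zeta$ on
$\Omega$, with $|\zeta|\le C\|Y\|_{C^1}$ for an absolute constant $C$, that has
the following properties.
\begin{enumerate}
\item $e^s=H^s$ on every orbit that stays over $N\setminus\overline D$.
\item $e^s$ generates a continuous flow $S_r$. This flow is the locally uniform
limit, as $T\to\infty$, of the flows $S_r^T$ of smooth fields $e_T=H^s+\zeta_T$
with $|\zeta_T|\le\frac1{10}$ and uniformly bounded $\dv_m e_T$.
\item Every bounded $\Phi^t$-invariant function $\vp$ satisfies
$\vp\circ S_r=\vp$ almost everywhere, for each $r$.
\end{enumerate}
The same holds with $H^u$ in place of $H^s$, for a field $e^u$.
\end{prop}

\begin{proof}
By (\ref{X}), the components $v\in\R^5$ in the frame (\ref{frame}) of a tangent
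vector transported by the flow satisfy
\begin{equation}
\label{linear}
\dot v=\rho\,(A_0+A_1)v\ ,\qquad A_0=\diag(-1,1,0,0,0)\ .
\end{equation}
For $Y=0$ the matrix $A_1$ maps the last frame vector to
$\frac1{100}(\rho\,\partial_{\tx}-\tanh\ell\ G)$ and annihilates the others. For
small $Y$ we thus have $\|A_1\|\le\frac1{50}$ and $|A_1H^s|\le C\|Y\|_{C^1}$.
Both $A_1$ and $\log\rho$ have bounded first derivative.

\emph{Approximate stable fields.} Pull $H^s$ back by the flow and write
\[
(\Phi^T)^*H^s=\exp(a_T)\,e_T\ ,\qquad e_T=H^s+\zeta_T\ ,\qquad
\zeta_T\perp H^s\ .
\]
Let $\partial=\partial_T-X$ be the derivative along backward orbits. Then
(\ref{linear}) gives $\partial a=\rho\alpha$ and $\partial\zeta=\rho Z$, with
$a_0=0$, $\zeta_0=0$ and
\[
\alpha=1-\langle A_1(H^s+\zeta),H^s\rangle\ ,\qquad
Z=-(\alpha+A_0)\zeta-\bigl(A_1(H^s+\zeta)\bigr)^\perp\ .
\]
For $|\zeta|\le\frac1{10}$ one has
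\begin{equation}
\label{contract}
\alpha\ge0.9\ ,\qquad\langle(D_\zeta Z)v,v\rangle\le-0.9\,|v|^2\ .
\end{equation}
Since $|Z|\le|A_1H^s|$ at $\zeta=0$, it follows that
$|\zeta_T|\le C\|Y\|_{C^1}\le\frac1{10}$ for all $T$. It also follows that, for
$0\le t\le T\le T'$,
\begin{equation}
\label{speed}
|\zeta_{T'}-\zeta_T|\le e^{-0.9\varsigma_T}\ ,\qquad
|D\Phi^t\,e_T|\le2e^{-0.9\varsigma_t}\ .
\end{equation}
By (\ref{slow}), $e_T$ converges locally uniformly to a field $e^s$. It has
property 1., and $|D\Phi^te^s|\le2e^{-0.9\varsigma_t}$ for all $t\ge0$.

\emph{Divergence.} The operators $\partial$ and $(\Phi^T)^*H^s$ commute, so that
$\partial\,e_T=e_T\,\partial-\rho\alpha\,e_T$. The derivatives $P=e_T(\zeta_T)$
and $Q=e_T(a_T)$ therefore vanish at $T=0$ and satisfy
\[
\partial P=\rho\bigl(-\alpha P+(D_\zeta Z)P+O(1)\bigr)\ ,\qquad
\partial Q=\rho\bigl(-\alpha Q+O(1+|P|)\bigr)\ .
\]
By (\ref{contract}) both are uniformly bounded. As $\Phi^T$ preserves $m$,
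\[
\dv_m e_T=\exp(-a_T)\,(\dv_m H^s)\circ\Phi^T-Q\ ,
\]
and this is uniformly bounded too. In particular, the Jacobian of $S^T_r$ lies
between $e^{-C'|r|}$ and $e^{C'|r|}$, with $C'$ independent of $T$.

\emph{Uniqueness of integral curves.} Consider two very short integral curves of
$e^s$ through a point $w$. Their forward images remain short, so $\rho$ is
nearly constant on them. Their lengths at time $t$ are thus
$O(e^{-0.8\varsigma_t(w)})$.

Write nearby orbits as $\Phi^t(w)\exp v(t)$, using the Lie algebra spanned by
(\ref{frame}). The field $\partial_{\tx}$ is central in this algebra, and the
$\ell$-derivatives of $\tanh\ell$ are $O(\rho^2)$. Hence
$\dot v=\rho(\Phi^tw)F_t(v)$, where $DF_t(v)=A_0+A_1(\Phi^tw)+O(|v|)$ uniformly
in $t$. At $t=0$ both curves are graphs over the $H^s$-axis. Take a point on
each with the same $H^s$-coordinate, and let $\Delta=(\Delta_s,\Delta^\perp)$ be
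the difference of the corresponding solutions. By the mean value theorem,
\[
\dot\Delta=\rho(\Phi^tw)(A_0+A_2)\Delta\ ,\qquad \|A_2\|\le\tfrac1{25}\ .
\]
This equation preserves the cone $|\Delta_s|\le|\Delta^\perp|$, and in that cone
$|\Delta^\perp(t)|\ge e^{-0.1\varsigma_t(w)}|\Delta^\perp(0)|$. Comparing the
two rates, we obtain $\Delta(0)=0$. So $e^s$ is uniquely integrable. The
convergence $S^T_r\to S_r$ now follows from the convergence of the fields
\cite[Theorem II.3.2]{Har64}.

\emph{Invariance.} Let $K\subset\Omega$ be compact and $\vp_0\in C_c(\Omega)$.
Since $\vp=\vp\circ\Phi^T$, the Jacobian bound gives
\[
\|\vp\circ S_r^T-\vp\|_{L^1(K)}\le(1+e^{C'|r|})\,\|\vp-\vp_0\|_{L^1(m)}
+\|\vp_0\circ\Phi^T\circ S^T_r-\vp_0\circ\Phi^T\|_{L^1(K)}\ .
\]
The last term tends to zero as $T\to\infty$, by (\ref{speed}) and (\ref{slow}).
The first is arbitrarily small. Together with Lemma~\ref{compose} this proves
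property 3. The unstable case follows on replacing $X$ by $-X$.
\end{proof}

The second ingredient is the ergodic decomposition.

\begin{prop}
\label{two}
There is $\ve_0>0$, depending only on $(N,h_0)$, $\gamma$ and $D$, with the
following property. If $\|Y\|_{C^1}<\ve_0$ and $g_\eta$ is scattering, then the
geodesic flow is ergodic on each of $U^+$ and $U^-$.
\end{prop}

\begin{proof}
Near $\gamma$ we use the coordinates
$z=\gamma(\theta)\exp(uH^u)\exp(sH^s)$ on $SN$. Let $r_0$ be so small that the
tube $|s|,|u|<10r_0$ is embedded and lies over $N\setminus\overline D$, and that
in it $ds(e)\in[\frac12,2]$ and $|du(e)|\le\frac12$ whenever
$|e-H^s|\le\frac1{10}$. We require the same with $s$ and $u$ interchanged. Put
$\nu=(\theta,\tx,\ell)$ and $\Lambda=\{s=u=0\}$. Parametrised by the arc length
$\sigma$ in $N$, the orbits in the tube are
\begin{equation}
\label{local}
(s,u,\nu)\mapsto(e^{-\sigma}s,e^\sigma u,R_\sigma\nu)\ ,\qquad
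R_\sigma(\theta,\tx,\ell)=(\theta+\sigma,\tx+\sigma\sinh\ell,\ell)\ .
\end{equation}
Let $\vp$ be a bounded invariant function. In all integrals below $\ell$ is
confined to an arbitrary compact interval.

\emph{Traces.} Let $\pi$ be the projection of $\{|s|,|u|<r_0\}$ to $\{s=0\}$
along the orbits of $S_r$. The maps $(r,w)\mapsto S_r^T(w)$, with $w\in\{s=0\}$,
are flow box coordinates whose Jacobians are bounded above and below, uniformly
in $T$. In the limit we obtain a homeomorphism that distorts measure by a
bounded factor. Two facts follow. First, by Proposition~\ref{stable} and
Fubini's theorem,
\begin{equation}
\vp=F\circ\pi\quad\text{almost everywhere}\ ,
\end{equation}
for a bounded function $F(u,\nu)$. Secondly,
\begin{equation}
\label{slab}
\pi_*\bigl(\mathbf 1_{|s|\le\delta}\,ds\,du\,d\nu\bigr)\le C\delta\,du\,d\nu\ .
\end{equation}
By Lemma~\ref{compose}, $\vp(\delta s,u,\nu)$ converges to $F(u,\nu)$ in $L^1$
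as $\delta\to0$. Hence $F$ inherits the invariance under (\ref{local}): for each
$\sigma$, almost everywhere,
\begin{equation}
\label{Finv}
F(u,\nu)=F(e^\sigma u,R_\sigma\nu)\quad\text{if }|u|,\,e^\sigma|u|<r_0\ .
\end{equation}
The unstable curves give in the same way a projection $\pi'$ to $\{u=0\}$ and a
function $F'(s,\nu)$, with $\vp=F'\circ\pi'$ and
$F'(s,\nu)=F'(e^\sigma s,R_{-\sigma}\nu)$.

\emph{The traces depend only on $\ell$.} Put $\delta=e^{-\sigma}$, and let
$|s|,|u|\le r_0/2$. The field $e^s$ is continuous and equals $\partial_s$ on
$\Lambda$. Therefore, uniformly as $\delta\to0$,
\[
\pi(\delta s,\delta u,\nu)=\bigl(\delta u+o(\delta),\ \nu+o(\delta)\bigr)\ .
\]
The Lipschitz constant of $R_\sigma$ is $O(\sigma)$, so (\ref{Finv}) gives
\[
\vp(\delta s,\delta u,\nu)=F\bigl(u+o(1),\ R_\sigma\nu+o(1)\bigr)\ .
\]
The argument of $F$ is a map of $(s,u,\nu)$ whose image measure has uniformly
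bounded density. This follows from (\ref{slab}), since $R_\sigma$ preserves
$d\nu$. We apply Lemma~\ref{compose}, repeat the argument for $F'$, and find
\begin{equation}
\label{match}
\int\bigl|F(u,R_\sigma\nu)-F'(s,R_{-\sigma}\nu)\bigr|\,ds\,du\,d\nu
\longrightarrow0\qquad(\sigma\to\infty)\ .
\end{equation}
The second term does not depend on $u$. Hence
\[
\int\bigl|F(u_1,R_\sigma\nu)-F(u_2,R_\sigma\nu)\bigr|\,du_1\,du_2\,d\nu
\longrightarrow0\ .
\]
This integral does not depend on $\sigma$, so it vanishes. Thus $F$ is
independent of $u$ for $|u|\le r_0/2$, and by (\ref{Finv}) for $|u|<r_0$. For
all but countably many $\ell$, the flow $R_\sigma$ is ergodic on the torus with
coordinates $(\theta,\tx)$. It follows that $F=F(\ell)$. Likewise
$F'=F'(\ell)$, and then (\ref{match}) shows that $F'=F$.

\emph{The homoclinic cylinder.} The non-vertical covectors tangent to
$c\times\R/L\Z$ and directed forwards along $c$ form an invariant three
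dimensional submanifold. Its incoming end lies in $\{s=0\}$ and its outgoing end
in $\{u=0\}$. Let $K$ be a small closed ball in the incoming end, with
$|u|<r_0/2$ on $K$. Choose $T$ so that $\Phi^TK$ lies in the outgoing end, with
$|s|<r_0/2$ on it.

Parametrise a transverse thickening of $K$ by $w(k,n)$, where $k\in K$,
$n\in\R^2$ and $w(k,0)=k$. Consider the points $w=w(k,\delta n)$ with $|n|\le1$.
The invariance of $\vp$ gives, for almost every $(k,n)$,
\begin{equation}
\label{tube}
F\bigl(\ell(\pi w)\bigr)=F\bigl(\ell(\pi'\Phi^Tw)\bigr)\ .
\end{equation}
As $\delta\to0$ the two arguments converge uniformly to $\ell(k)$ and
$\ell(\Phi^Tk)$.

Their distributions with respect to $dk\,dn$ have uniformly bounded densities.
Indeed, $w$ lies in a slab $|s|\le C\delta$, and $\pi w$ lies within distance
$C\delta$ of the hypersurface $c\times\R/L\Z\times\R$ of $\{s=0\}$. By
(\ref{slab}), the points $w$ with $\ell(\pi w)\in I$ therefore have volume at
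most $C\delta^2|I|$, for any measurable $I\subset\R$. The same applies to the
right-hand side of (\ref{tube}), since $\Phi^T$ is a fixed diffeomorphism.

Lemma~\ref{compose} now yields $F(\ell(k))=F(\ell(\Phi^Tk))$ almost everywhere
on $K$. Every orbit on the cylinder passes through such a ball, so that
\begin{equation}
\label{relation}
F(\ell)=F\bigl(\ell'(x,\ell)\bigr)\quad\text{for almost all }(x,\ell)\ .
\end{equation}
Given $\ell_0\ne0$, the scattering property provides $x_0$ with
$\partial_x\ell'(x_0,\ell_0)\ne0$. Near $(x_0,\ell_0)$ we can use $(\ell',\ell)$
as coordinates. Then (\ref{relation}) shows that $F$ is almost everywhere
constant near $\ell_0$. Hence $F$ is constant on $\ell>0$ and on $\ell<0$.

\emph{The trace determines $\vp$.} The horocycle flow on $SN$ is minimal
\cite{Hed36}, and the annulus $\{s=0,\ |u|<r_0/2\}\subset SN$ is transverse to
it. By compactness there are $r_1,\ve_1>0$ such that this annulus meets every
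curve $z:[0,r_1]\to SN$ with $|\dot z-H^s|\le\ve_1$. We choose $\ve_0$ so small
that Proposition~\ref{stable} applies and gives $|\zeta|\le\ve_1$. Then every
orbit of $S_r$ enters the open set $W=\pi^{-1}\{|u|<r_0\}$, and so $\Omega$ is
the union of the sets $S_rW$ with $r$ rational. If $F=0$, then $\vp=0$ almost
everywhere on $W$, and hence on $\Omega$.

The linear map $\vp\mapsto F$ is thus injective, and its range has dimension at
most two. The indicator functions of $U^\pm$ therefore span the space of bounded
invariant functions.
\end{proof}

\section{Quantum ergodicity}
\label{sec4}

Let $\{\psi_n\}$ be an orthonormal basis of eigenfunctions of $-\Delta_g$ on
$M$, with eigenvalues $E_n$ and counting function $\mathcal N(E)$. For a
classical pseudodifferential operator $A$ of order zero with principal symbol
$a$, we put $\bar a=\int a\,dm$ and
\begin{equation}
S_2(E,A)=\frac1{\mathcal N(E)}\sum_{E_n\le E}
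\bigl|\langle\psi_n,A\psi_n\rangle-\bar a\bigr|^2\ .
\end{equation}

The mechanism is best seen in spinor notation. Let $M_+=\{0<x<L/2\}$. The map
$\psi\mapsto(\psi,\psi\circ\iota)|_{M_+}$ identifies $L^2(M)$ with
$L^2(M_+)\otimes\C^2$, and it turns $\iota$ into $\sigma_1$. A symbol $a$
becomes the matrix $B=\diag(a,a\circ\iota)$ on $S^*M_+$, and its time evolution
is
\begin{equation}
B(t)=d^\dagger(t)\,(B\circ\Phi_+^t)\,d(t)\ ,\qquad d(t)=\sigma_1^{\,r(t)}\ .
\end{equation}
Here $\Phi_+^t$ is the billiard flow of $M_+$, and $r(t)$ counts the
reflections. This is the transport law of \cite{BolGla00}, with structure group
$\{1,\sigma_1\}$. By Proposition~\ref{two}, the time averages of $B(t)$ converge
in $L^2$ to
\begin{equation}
\label{limit}
\bar a\,\mathbf 1+\Bigl(\int a\,\sgn p\ dm\Bigr)\,(\sgn p)\,\sigma_3\ .
\end{equation}
The second term anticommutes with $\sigma_1$. It is therefore invisible in
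eigenfunctions of definite parity, and we have to ensure that almost all
eigenfunctions are of this kind, whatever the basis.

\begin{theorem}
\label{main}
Let $(N,h_0)$ be a closed connected oriented hyperbolic surface. Every
$C^\infty$-neighbourhood of the product metric on $M=N\times\R/\Z$ contains a
smooth metric $g$ with the following properties.
\begin{enumerate}
\item The geodesic flow of $g$ is not ergodic. It has exactly two ergodic
components, which are open sets of Liouville measure $1/2$.
\item For every orthonormal basis $\{\psi_n\}$ of eigenfunctions of $\Delta_g$
and every classical pseudodifferential operator $A$ of order zero,
\begin{equation}
\label{qe}
\lim_{E\to\infty}S_2(E,A)=0\ .
\end{equation}
Hence each such basis has a subsequence of density one, independent of $A$,
along which $\langle\psi_n,A\psi_n\rangle\to\bar a$.
\end{enumerate}
\end{theorem}

\begin{proof}
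We choose $h$, $L$, $\eta$ and a parameter $\ve$, in this order. At the end we
identify $\R/L\Z$ with $\R/\Z$ by scaling.

\emph{The unperturbed spectrum.} We take $h$ close to $h_0$ and with simple
spectrum $0=\mu_0<\mu_1<\cdots$. This is possible by the usual splitting and
Baire argument \cite{Uhl76}, applied to conformal factors supported in $D_0$.
Indeed, under $h\mapsto e^{2tw}h$ a multiple eigenvalue $\mu$ splits to first
order according to the form $(u,u')\mapsto-2\mu\int wuu'$ on its real
eigenspace. By unique continuation, this form is not scalar for some
$w\in C_c^\infty(D_0)$. Let $u_j$ be the real normalised eigenfunctions of $h$.

Next we take $L$ close to $1$ such that, with $\omega_k=2\pi k/L$, the numbers
$\mu_j+\omega_k^2$ for $j,k\ge0$ are all distinct. This excludes only countably
many $L$. For $\eta=0$ the even eigenfunctions are then $u_j\cos\omega_kx$, with
$k\ge0$, and the odd ones are $u_j\sin\omega_kx$, with $k\ge1$. The spectrum is
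simple in each parity. Finally, let $\cU$ be a small convex open neighbourhood
of zero in $\cE$. We take $h$ so close to $h_0$, and $\cU$ so small, that
$\|Y\|_{C^1}<\ve_0$ on $\cU$.

\emph{Splitting of the doublets.} For $\eta\in\cU$ the metrics $g_{\ve\eta}$
depend analytically on $\ve\in[0,1]$. By analytic perturbation theory
\cite[Chapter VII]{Kat76}, their even and odd spectra consist of analytic
branches $E^+_{jk}(\ve)$ and $E^-_{jk}(\ve)$, which start at $\mu_j+\omega_k^2$.

The Dirichlet form is $\int(f|d_y\psi|^2+f^{-1}|\partial_x\psi|^2)$ and the
squared norm is $\int f|\psi|^2$, both with respect to the product volume. Since
$f=1+\ve\,\partial_x\eta+O(\ve^2)$, the initial slope of the branch with
normalised real eigenfunction $\psi$ is
\[
\int\partial_x\eta\,\bigl(|d_y\psi|^2-|\partial_x\psi|^2-E\psi^2\bigr)\ .
\]
We insert the eigenfunctions and use $\int\partial_x\eta\,dx=0$ and
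$|du_j|^2-\mu_ju_j^2=\frac12\Delta_h(u_j^2)$. For $k\ge1$ this gives
\begin{equation}
\frac{dE^\pm_{jk}}{d\ve}(0)=\pm I_{jk}(\eta)\ ,\qquad
I_{jk}(\eta)=\frac1{2L}\int_M\partial_x\eta\ \cos(2\omega_kx)\ \Delta_h(u_j^2)\ .
\end{equation}

There is $j_0$ such that, for $j>j_0$, the number $\mu_j$ exceeds the first
Dirichlet eigenvalue of $D_0$. Then $u_j$ has a zero in $D_0$. If $u_j^2$ were
harmonic on $D_0$, it would vanish there identically by the minimum principle,
contrary to unique continuation. Taking $\eta=b(y)\sin(2\omega_kx)$ with
$b\in C_c^\infty(D_0)$, we see that $I_{jk}$ is a non-zero continuous linear
functional on $\cE$ for all $j>j_0$ and $k\ge1$.

By Baire's theorem and Lemma~\ref{generic}, we can choose $\eta\in\cU$ such that
none of these functionals vanishes and all $g_{\ve\eta}$ with $0<\ve\le1$ are
scattering. Apart from the pairs $E^\pm_{jk}$ with $j\le j_0$, any two branches
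now differ at $\ve=0$ in their value or in their slope. They therefore meet at
only finitely many $\ve$. We fix $\ve\in(0,1]$ outside the resulting countable
set and put $g=g_{\ve\eta}$. Proposition~\ref{two} gives assertion 1.

Every eigenvalue of $g$ is simple, unless it lies on a branch with $j\le j_0$.
The min-max principle for the derivative, or the Feynman--Hellmann formula,
gives $|dE^\pm_{jk}/d\ve|\le CE^\pm_{jk}$. So only $O(E^{1/2})$ of these
exceptional branches lie below $E$, whereas $\mathcal N(E)\asymp E^{3/2}$ by
Weyl's law. Thus, in any orthonormal eigenbasis, all $\psi_n$ outside a set of
density zero are even or odd.

\emph{The variance.} Put
\[
A'=\tfrac12(A+\iota A\iota)-\bar a\ ,\qquad
A_T=\frac1T\int_0^Te^{it\sqrt{-\Delta_g}}\,A'\,e^{-it\sqrt{-\Delta_g}}\,dt\ .
\]
If $\psi_n$ is even or odd, then
$\langle\psi_n,A\psi_n\rangle-\bar a=\langle\psi_n,A_T\psi_n\rangle$. The other
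$\psi_n$ contribute $o(1)$ to $S_2$, as $A$ is bounded. By Egorov's theorem, the
principal symbol of $A_T$ is the time average $a'_T$ of
$a'=\frac12(a+a\circ\iota)-\bar a$. The Cauchy--Schwarz inequality and the local
Weyl law (see \cite{Zel87,Col85} for both theorems) give
\[
\limsup_{E\to\infty}S_2(E,A)\le
\lim_{E\to\infty}\frac1{\mathcal N(E)}\sum_{E_n\le E}\|A_T\psi_n\|^2
=\int|a'_T|^2\,dm\ .
\]
The function $a'$ has mean zero and is invariant under $\iota$, so it is
orthogonal to both $1$ and $\sgn p$. By Proposition~\ref{two} and the mean
ergodic theorem, the right-hand side tends to zero as $T\to\infty$. This proves
(\ref{qe}). The subsequence is obtained by the standard diagonal argument
\cite{Zel87,Col85}.
\end{proof}

\section{Discussion}
\label{sec5}

In terms of Wigner transforms, Theorem~\ref{main} says that almost every
eigenfunction converges to Liouville measure. It thus puts half of its mass on
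$U^+$ and half on $U^-$, although no geodesic passes from one of these open sets
to the other. In no eigenbasis does a subsequence of positive density
concentrate on one ergodic component.

The classical constant of motion does survive, but only off the diagonal. Let
$a$ be odd under $\iota$, with $\int a\,\sgn p\ dm\ne0$. Then the second term in
(\ref{limit}) is non-zero, and the time averages of $A$ do not become small.
They couple even and odd eigenfunctions of nearby frequencies. Our example
therefore shows that the off-diagonal condition in the characterisation of
ergodicity in \cite{Zel90,Sun97} cannot be omitted, even for smooth metrics on
closed manifolds.

A simple example shows why the splitting of the doublets had to be proved. The
geodesic flow of the circle also has two ergodic components that are exchanged
by a reflection. The basis of sines and cosines is polarised along $\sigma_1$
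and is quantum ergodic. Because of the degeneracy, however, one may equally well
use the travelling waves $e^{\pm i\omega_kx}$, and each of these concentrates on
a single component. For the metrics of Theorem~\ref{main} such a choice is
possible at most on a set of density zero.

Finally, our construction uses one direction for the conserved sign and two for
the hyperbolic motion, and it relies on compactly supported perturbations. It
does not decide whether quantum ergodicity implies ergodicity on closed
surfaces, or for real analytic metrics.

\end{document}
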